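\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\def\bbz{\mathbb{Z}}
\def\bbq{\mathbb{Q}}
\def\bbr{\mathbb{R}}
\def\bbc{\mathbb{C}}
\def\bba{\mathbb{A}}
\def\bbg{\mathbb{G}}
\def\bbe{\mathbb{E}}
\def\ocal{\mathcal{O}}
\def\hcal{\mathcal{H}}
\def\scal{\mathcal{S}}
\def\one{\mathbf{1}}
\def\vare{\varepsilon}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Symp{Sp}
\DeclareMathOperator\Tr{Tr}

\begin{document}
\title{Prime Pairs in Thin Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11N32, 11N35, 20H10}

\begin{abstract}
Bourgain, Gamburd and Sarnak conjectured that an orbit of a non-elementary subgroup of $\SL_2(\bbz)$ has a Zariski dense set of points with both coordinates prime, unless a congruence prevents it. We prove this for every group which contains a parabolic element, with no condition on the critical exponent or the spectral gap. The same holds for two linear forms on an orbit of any Zariski dense subgroup of $\SL_d(\bbz)$ or $\Symp_d(\bbz)$ which contains a transvection.
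\end{abstract}
\maketitle

\section{Introduction}
Our aim is to pass from almost primes to primes in the affine sieve, for a product of two linear forms and a class of groups whose orbits can be very sparse. We begin with the setting of \cite{BGS}. Let $\Gamma$ be a subgroup of $\SL_d(\bbz)$ with Zariski closure $\bbg$, let $\ocal=\Gamma v$ be the orbit of a non-zero vector $v\in\bbz^d$, and let $f$ be a rational polynomial which takes integer values on $\ocal$. The pair $(\ocal,f)$ is called \emph{primitive} if for every $q\ge 1$ there is $x\in\ocal$ with $\gcd(f(x),q)=1$. As usual in this subject, a value of a polynomial is called prime if its absolute value is prime.

Salehi Golsefidy and Sarnak \cite{SS} proved the general saturation theorem: if $\bbg$ is Levi-semisimple, then $f$ has at most $r$ prime factors outside a fixed finite set on a Zariski dense subset of $\ocal$, for some finite $r$. They point out that their $r$ is far from the least possible one. The least value is predicted by the main conjecture of Bourgain, Gamburd and Sarnak \cite{BGS}, a non-abelian form of Schinzel's hypothesis. It says that if $\bbg$ is simply connected and almost simple, and $(\ocal,f)$ is primitive, then one can take for $r$ the number of irreducible factors of $f$. The basic example (see \cite{BGS,S1}) is $f=x_1x_2$ on an orbit of a non-elementary subgroup of $\SL_2(\bbz)$.

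For lattices, cases of the conjecture are proved in \cite{NS,HN}. For thin subgroups of $\SL_2(\bbz)$ with critical exponent $\delta$, a single linear form takes almost every admissible value, and so takes prime values, when $\delta$ is very close to $1$. This is due to Bourgain and Kontorovich \cite{BK} for free groups without parabolics and $\delta>0.99995$, and to Zhang \cite{Zh} for groups with parabolics and $\delta>0.998317$. Two forms can be made prime one after the other if a suitable subgroup fixes the first and moves the second. This is how Sarnak \cite{S2} finds twin primes in Apollonian packings. In general there is no such subgroup. A parabolic element then gives arithmetic progressions in $\ocal$ along which both forms vary, and on each of them the question is of the same type as the twin prime conjecture.

Recall that a \emph{transvection} is a map $x\mapsto x+\ell(x)u$, where $u$ is a non-zero vector, $\ell$ is a non-zero linear form and $\ell(u)=0$. Our main result is the following.

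\begin{thm}\label{t:main}
Let $d\ge2$, and let $\Gamma\subseteq\SL_d(\bbz)$ be a group which contains a transvection and whose Zariski closure $\bbg$ is $\SL_d$ or a symplectic group $\Symp_d$. Let $f_1,f_2$ be rational polynomials of degree one whose linear parts are linearly independent. Assume that they take integer values on $\ocal=\Gamma v$ and that $(\ocal,f_1f_2)$ is primitive. Then
\[
\{\gamma\in\Gamma\mid f_1(\gamma v)\text{ and }f_2(\gamma v)\text{ are prime}\}
\]
is Zariski dense in $\bbg$. Moreover there is $c>0$ such that, for all large $T$, at least $T^{1+c}$ points $x\in\ocal$ with $\|x\|\le T$ have $f_1(x)$ and $f_2(x)$ prime.
\end{thm}

\begin{cor}\label{c:SL2}
Let $\Gamma$ be a non-elementary subgroup of $\SL_2(\bbz)$ which contains a parabolic element, and let $\ocal=\Gamma v$. The points of $\ocal$ with both coordinates prime are Zariski dense in $\bba^2$ if and only if $(\ocal,x_1x_2)$ is primitive.
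\end{cor}

\begin{remark}
\begin{enumerate}
\item For every $\vare>0$, some of these orbits have only $O(T^{1+\vare})$ points of norm at most $T$ (see Remark~\ref{r:sparse}). So $c$ must depend on $\Gamma$.
\item The theorem applies to the thin monodromy groups in $\Symp_4(\bbz)$ found in \cite{BT}, among them that of the quintic mirror family.
\item The proof is unconditional, and it does not use expansion in congruence quotients. It uses Siegel's theorem, so the range of $T$ is not effective.
\item The conjecture is not proved here for groups without transvections, or for three or more forms. Nor do we address the question, raised in \cite{SS}, of whether saturation fails for tori.
\end{enumerate}
\end{remark}

Let us describe the proof. Restricting to a plane which is preserved by two transvections, we reduce Theorem~\ref{t:main} to a model case. Let $\lambda$ be a positive even integer, and put
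\[
U=\begin{pmatrix}1&\lambda\\0&1\end{pmatrix},\qquad
V=\begin{pmatrix}1&0\\\lambda&1\end{pmatrix},\qquad
\Delta=\langle U,V\rangle .
\]
Let $z=(z_1,z_2)$, where $z_1,z_2$ are coprime positive integers and $\gcd(z_1z_2,\lambda)=1$. All the points of $\Delta z$ are primitive and congruent to $z$ modulo $\lambda$. Let $F_1,F_2$ be the affine functions given by
\[
F_i(z+\lambda(n,h))=a_in+b_ih+c_i,
\]
where $a_i,b_i,c_i$ are integers, and put $D=a_1b_2-a_2b_1$. We assume that
\begin{equation}\label{e:hyp}
\begin{gathered}
b_1b_2D\ne0,\quad\text{every prime factor of $D$ divides $\lambda$, and}\\
\text{every prime factor of $\lambda$ divides $a_1,a_2,b_1,b_2$ but not $c_1c_2$.}
\end{gathered}
\end{equation}

\begin{thm}\label{t:model}
In this setting there is $c>0$ such that, for all large $T$, at least $T^{1+c}$ points $w\in\Delta z$ with $\|w\|\le T$ have $F_1(w)$ and $F_2(w)$ prime.
\end{thm}

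This is proved in three steps. Put $q_h=z_2+\lambda h$. Since $U$ sends $z+\lambda(n,h)$ to $z+\lambda(n+q_h,h)$, for $q_h>0$ there is a set $B_h\subseteq\bbz/q_h\bbz$ such that
\begin{equation}\label{e:Bh}
z+\lambda(n,h)\in\Delta z\iff (n\bmod q_h)\in B_h.
\end{equation}
The first step shows that $B_h$ usually has polynomial size. The exponent may be very small.

\begin{thm}\label{t:classes}
There is $0<\eta<1/2$ such that $|B_h|\ge H^\eta$ for all but $O(H^{1-\eta})$ of the integers $h$ with $1\le q_h\le H$.
\end{thm}

The second step is the main point. If the moduli are pairwise coprime and $n$ has a much longer range than $h$, then two functions of linear forms cannot detect the conditions \eqref{e:Bh}. This is true for arbitrary functions, so the parity obstruction of sieve theory does not arise. It is also true for arbitrary sets of residues.

\begin{thm}\label{t:transfer}
Let $0<\eta<1$ and $k=\lceil4/\eta\rceil$. Let $H\ge2$ be an integer and $\hcal\subseteq[-H,H]\cap\bbz$. For $h\in\hcal$, let $q_h\le H$ be any pairwise coprime positive integers, let $B_h\subseteq\bbz/q_h\bbz$ be any sets with $|B_h|\ge H^\eta$, and put $\nu_h=\frac{q_h}{|B_h|}\one_{B_h}$. Let $\alpha_i,b_i$ be integers of absolute value at most $M\le H$ with $\alpha_1\alpha_2(\alpha_1b_2-\alpha_2b_1)\ne0$. Then for any interval $I$ of $N\ge H^{5k}$ integers, and any $g_1,g_2:\bbz\to\bbc$ bounded by $1$,
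\[
\sum_{n\in I}\sum_{h\in\hcal}(\nu_h(n)-1)\,g_1(\alpha_1n+b_1h)\,g_2(\alpha_2n+b_2h)\ll_\eta MNH^{1-\eta/4}.
\]
\end{thm}

The idea of removing a congruence condition on $n$ modulo the shift is due to Tao \cite{Ta}, in his work on Chowla's conjecture. Helfgott and Radziwi\l\l\ \cite{HR}, followed by Pilatte \cite{Pi}, did this by bounding high traces of the associated graph, and we use their method. In those works there is one residue class for each modulus. Here there are $H^\eta$ classes, so a trace of bounded order suffices and the saving is a power of $H$. Such a saving is enough for functions supported on the primes.

We make the moduli coprime by asking $q_h$ to be prime. What is left is a problem about three linear forms in a box of size $N\times H$, where $H$ is a very small power of $N$. For fixed forms this would require primes in intervals which are too short for the classical theory. So we use the group once more, and let the forms vary. We have $F_i(V^m(z+\lambda(n,h)))=x_i$, where
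\begin{equation}\label{e:forms}
x_i=\alpha_in+b_ih+\beta_i,\qquad \alpha_i=a_i+\lambda b_im,\qquad \beta_i=c_i+b_iz_1m\qquad(i=1,2).
\end{equation}
Note that $\alpha_1b_2-\alpha_2b_1=D$ for every $m$. We also write $x_0=q_h=z_2+\lambda h$.

\begin{thm}\label{t:dense}
Assume \eqref{e:hyp} and that $b_1,b_2,D>0$. Fix $0<\kappa\le1/10$ and $A\ge10$, and put $M=\lfloor H^\kappa\rfloor$ and $N=H^A$. There is a constant $C\ge1$ such that the following holds for all large $H$. For some integer $M<m\le2M$, there are $\gg NH(\log H)^{-3}$ pairs $(n,h)$ with $|n|\le CN$ and $1\le x_0\le H$ for which $x_0$, $x_1$ and $x_2$ are prime.
\end{thm}

The average over $m$ is used twice in the proof of Theorem~\ref{t:dense}. First it reduces a condition on many progressions to a single bound for exponential sums, in the spirit of the concatenation theorems of \cite{TZ}. Then it supplies a small extra factor in a mean value of Dirichlet polynomials, much as the small prime factors do in \cite{MR}.

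We end the introduction with some notation. The letter $p$ denotes a positive prime. The functions of von Mangoldt, M\"obius and Euler are $\Lambda$, $\mu$ and $\varphi$, and $\tau$ is the divisor function. We write $e(\theta)=e^{2\pi i\theta}$, and $\widehat g(\theta)=\sum_xg(x)e(\theta x)$ for a finitely supported function $g$ on $\bbz$. A starred sum is over reduced residues. We put
\[
\chi_Q(x)=\frac{Q}{\varphi(Q)}\one_{\gcd(x,Q)=1}.
\]
Outside Section~\ref{s:transfer}, implied constants may depend on the group, the base point, the forms and all fixed exponents.

\section{Residue classes in the orbit.}
This section is devoted to Theorem~\ref{t:classes}. The first lemma is an elementary case of Beardon's theorem \cite{Be} that a non-elementary group with a parabolic element has critical exponent larger than $1/2$.

\begin{lem}\label{l:growth}
There is $0<\vare<1$ such that, for large $Y$, the orbit $\Delta z$ has $\gg Y^{1+3\vare}$ points $(a,b)$ with $0<a<b\le Y$.
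\end{lem}
\begin{proof}
As the harmonic series diverges, we can choose $J$, and then $\sigma=1+3\vare$, such that $\sum_{j=1}^J(\lambda j+1)^{-\sigma}\ge1$. Let $s(Y)$ be the number of finite sequences $(j_1,\dots,j_r)$ in $\{1,\dots,J\}$, the empty one included, with $\prod(\lambda j_i+1)\le Y$. Then $s(Y)\ge1$ for $Y\ge1$, and $s(Y)\ge\sum_{j\le J}s(Y/(\lambda j+1))$ for $Y\ge\lambda J+1$. By induction on $\lfloor Y\rfloor$, we get $s(Y)\ge(Y/(\lambda J+1))^\sigma$ for all $Y\ge1$.

To such a sequence attach the point $(a,b)=V(\cdots U^{j_3}V^{j_2}U^{j_1})z$. It satisfies $0<a<b\ll\prod(\lambda j_i+1)$. Different sequences give different words in the letters $U,V$. On the open positive quadrant both letters increase the sum of the coordinates, and their images lie on opposite sides of the diagonal. Hence different words give different points.
\end{proof}

\begin{remark}\label{r:sparse}
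In the other direction, take $z=(1,1)$. In a reduced word applied to $z$, each block $U^j$ or $V^j$ multiplies the maximum norm by at least $\lambda|j|-1$. So $\Delta z$ has $O(T^\sigma)$ points of norm at most $T$ whenever $2\sum_{j\ge1}(\lambda j-1)^{-\sigma}<1$. For any given $\sigma>1$, this holds if $\lambda$ is large.
\end{remark}

We use the following form of Linnik's theorem: for fixed $\vare>0$ and large $P$,
\begin{equation}\label{e:Linnik}
\#\{p\le P\mid p\equiv a \bmod q\}\gg_\vare\frac{P}{q^{1+\vare}\log P}\qquad\text{if }\gcd(a,q)=1\text{ and }q^8\le P.
\end{equation}
For large $q$ this is \cite[Theorem 3]{Ma}, and for bounded $q$ it follows from the prime number theorem in progressions.

\begin{proof}[Proof of Theorem~\ref{t:classes}]
Let $H$ be large, and put $Y=H^{1/36}$, $P=Y^9=H^{1/4}$ and $\eta=\vare/36$. If $(a,b)$ is as in Lemma~\ref{l:growth}, then $\gcd(a,\lambda b)=1$. Applying a power of $U$, we see that $(p,b)\in\Delta z$ for every prime $p\equiv a\bmod\lambda b$. The pair $(p,b)$ determines $a$, as $0<a<b$. By \eqref{e:Linnik}, we obtain $\gg PY^{2\vare}/\log P$ distinct points $(p,b)\in\Delta z$ with $1\le b\le Y<p\le P$.

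For each $p$ that occurs, let $C_p\subseteq\bbz/p\bbz$ be the set of residues of the corresponding integers $b$. These residues are distinct, and $p\nmid\lambda$. Therefore
\[
r_0:=\sum_p\frac{|C_p|}{p}\ge2Y^\vare=2H^\eta .
\]
Let $r(h)$ be the number of $p$ with $(q_h\bmod p)\in C_p$. Then $r(h)-r_0=\sum_p\xi_p(h)$, where $\xi_p(h)=\one_{C_p}(q_h)-|C_p|/p$ has period $p$ and mean zero. We sum over the $h$ with $1\le q_h\le H$. The Chinese remainder theorem gives $\sum_h\xi_p(h)\xi_{p'}(h)\ll P^2$ for $p\ne p'$, and we also have $\sum_h\xi_p(h)^2\ll H|C_p|/p$. Hence
\[
\sum_h(r(h)-r_0)^2\ll Hr_0+P^4\ll Hr_0 .
\]
So, with $O(H^{1-\eta})$ exceptions, we have $r(h)\ge H^\eta$ and $q_h>P$.

Fix such an $h$, and let $p$ be counted by $r(h)$. There is $(p,b)\in\Delta z$ with $q_h\equiv b\bmod p$. Since also $q_h\equiv z_2\equiv b\bmod\lambda$, a power of $V$ sends $(p,b)$ to $(p,q_h)$. Thus $(p-z_1)/\lambda$ represents a class in $B_h$. Different primes give different classes, because $p\le P<q_h$. Hence $|B_h|\ge r(h)\ge H^\eta$.
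\end{proof}

\section{Removing the congruence conditions.}\label{s:transfer}
Here we prove Theorem~\ref{t:transfer}, and the implied constants depend only on $\eta$. For $t\in\bbz$, define a real matrix $A_t$, with rows and columns indexed by the integers in $[-2MH,2MH]$, by
\[
A_t(\alpha_1a+b_1h,\ \alpha_2a+b_2h)=\nu_h(t+a)-1\qquad(1\le a\le H,\ h\in\hcal).
\]
All the other entries are zero. Since $\alpha_1b_2-\alpha_2b_1\neq0$, a position comes from at most one pair $(a,h)$, which we call its label.

\begin{lem}\label{l:trace}
We have $\frac1N\sum_{t\in I}\|A_t\|\ll H^{1-\eta/4}$, where $\|\cdot\|$ is the operator norm.
\end{lem}
\begin{proof}
We start from
\[
\|A_t\|^{2k}\le\Tr\big((A_tA_t^*)^k\big)=\sum A_t(r_1,s_1)A_t(r_2,s_1)A_t(r_2,s_2)\cdots A_t(r_k,s_k)A_t(r_1,s_k).
\]
The sum may be restricted to closed paths in which all $2k$ positions have labels, say $(a_1',h_1),\dots,(a_{2k}',h_{2k})$. This set of paths does not depend on $t$. Since $\alpha_1\alpha_2\ne0$, a row or a column has at most one position with a given value of $h$. So a path is determined by $r_1$ and the sequence $(h_1,\dots,h_{2k})$.

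A path contributes $\prod_j(\nu_{h_j}(t+a_j')-1)$. As a function of $t$, this is bounded by $H^{2k}$ and has a period at most $H^{2k}$. So its average over $I$ differs from its mean over a period by $O(H^{4k}/N)=O(H^{-k})$. By the Chinese remainder theorem, the mean over a period is a product of one factor for each distinct value $h$ in the sequence.

If $h$ occurs exactly once, its factor is zero, because $\nu_h$ has mean $1$. Suppose that $h$ occurs $j\ge2$ times. By H\"older's inequality, its factor is bounded by the mean of $|\nu_h-1|^j$. Both the maximum and the mean square of $|\nu_h-1|$ are at most $q_h/|B_h|\le H^{1-\eta}$, so this mean is at most $H^{(1-\eta)(j-1)}$.

Thus only sequences with $l\le k$ distinct values have a non-zero mean. There are $O(H^l)$ of these, and for each of them the mean is bounded by $H^{(1-\eta)(2k-l)}$. There are at most $5MH\le5H^2$ choices of $r_1$, and hence
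\[
\frac1N\sum_{t\in I}\|A_t\|^{2k}\ll H^2\Big(\sum_{l\le k}H^{2k(1-\eta)+\eta l}+H^{2k}H^{-k}\Big)\ll H^{2+2k-\eta k}.
\]
The lemma follows from H\"older's inequality, as $1/k\le\eta/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:transfer}]
Let $\Theta(n)$ be the inner sum over $h$, so that $\Theta(n)\ll H^2$. Then
\[
\sum_{n\in I}\Theta(n)=\frac1H\sum_{t\in I}\sum_{a=1}^H\Theta(t+a)+O(H^3).
\]
For each $t$ we have
\[
\Big|\sum_{a=1}^H\Theta(t+a)\Big|=\Big|\sum_{r,s}A_t(r,s)\,g_1(\alpha_1t+r)\,g_2(\alpha_2t+s)\Big|\le5MH\|A_t\|.
\]
Since $H^3\le N$, the theorem follows from Lemma~\ref{l:trace}.
\end{proof}

\section{The dense case I.}\label{s:denseI}
In this section and the next one we work in the setting of Theorem~\ref{t:dense}, with $H$ large. We write $\bbe$ for the average over the integers $M<m\le2M$. For these $m$ we have $\alpha_i>0$ and $\alpha_i\asymp M$. Put
\[
L=\log H,\qquad X=MN,\qquad K=C_0MX/H,
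\]
where $C_0$ is a constant chosen below. Fix a non-zero smooth function $\psi:\bbr\to[0,1]$ supported in $[1,2]$, and define
\[
W_m(x_1,x_2)=\one_{X<x_1\le2X}\ \psi\Big(K\log\frac{\alpha_1x_2}{\alpha_2x_1}\Big),
\]
with $W_m=0$ if $x_2\le0$. By \eqref{e:forms},
\begin{equation}\label{e:inverse}
Dh=\alpha_1(x_2-\beta_2)-\alpha_2(x_1-\beta_1),\qquad Dn=b_2(x_1-\beta_1)-b_1(x_2-\beta_2).
\end{equation}
On the support of $W_m$ we have $\alpha_1x_2-\alpha_2x_1\asymp MX/K=H/C_0$, and this number is positive and equal to $Dh+O(M^2)$. So we can fix $C_0$, and then $C\ge2$, such that
\begin{equation}\label{e:support}
W_m(x_1,x_2)\ne0\ \Longrightarrow\ 1\le x_0\le H,\quad |n|\le CN,\quad X/C\le x_1,x_2\le CX.
\end{equation}
For a function $F$ on the positive integers, put
\[
\scal(F)=\bbe\sum_{n,h\in\bbz}W_m(x_1,x_2)F(x_0)\Lambda(x_1)\Lambda(x_2).
\]
We want to show that $\scal(\Lambda)\gg NH$. Let $R=L^{360}$. Following Heath-Brown \cite{HB}, we compare $\Lambda$ with
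\[
\Lambda_R(x)=\sum_{q\le R}\frac{\mu(q)}{\varphi(q)}\sideset{}{^*}\sum_{a\bmod q}e(ax/q)=\sum_{q\le R}\mu(q)^2\prod_{p\mid q}(\chi_p(x)-1).
\]
The rest of this section proves the following.

\begin{prop}\label{p:minor}
We have $\scal(\Lambda-\Lambda_R)\ll NH/L$.
\end{prop}

Define $w:\bbz\to\bbr$ by $w(Dh)=(\Lambda-\Lambda_R)(q_h)$ if $1\le q_h\le H$, and let $w$ vanish at all the other integers. It is supported in an interval of length $O(H)$.

\begin{lem}\label{l:w}
We have $\|w\|_2^2\ll HL$ and $\|\widehat w\|_\infty\ll HL^4R^{-1/2}$.
\end{lem}
\begin{proof}
We have $\sum_{x\le H}\Lambda(x)^2\ll HL$, and the dual form of the large sieve gives $\sum_{x\le H}\Lambda_R(x)^2\ll(H+R^2)\sum_{q\le R}1/\varphi(q)\ll HL$. This proves the first bound.

The condition $x\equiv z_2\bmod\lambda$ can be detected by additive characters. So for the second bound it is enough to treat $\sum_{x\le H}(\Lambda-\Lambda_R)(x)e(\theta x)$. Write $\theta=a/q+\xi$ with $\gcd(a,q)=1$, $q\le H/R^3$ and $|\xi|\le R^3/(qH)$. Any other fraction with denominator at most $R$ is at distance at least $1/(2qR)$ from $\theta$. Hence
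\[
\sum_{x\le H}\Lambda_R(x)e(\theta x)=\one_{q\le R}\frac{\mu(q)}{\varphi(q)}\sum_{x\le H}e(\xi x)+O(H/R).
\]
If $q\le R$, the same formula holds for $\Lambda$, by the Siegel--Walfisz theorem. If $q>R$, Vinogradov's estimate gives
\[
\sum_{x\le H}\Lambda(x)e(\theta x)\ll\big(Hq^{-1/2}+H^{4/5}+(Hq)^{1/2}\big)L^4\ll HL^4R^{-1/2}.
\]
For both of these facts see \cite[Chapters 25 and 26]{Da}.
\end{proof}

Let $\rho(j)=\sum_yw(y+j)w(y)$, so that $|\widehat w(\theta)|^2=\sum_j\rho(j)e(j\theta)$. For a positive integer $Q$, put $\sigma(Q)=Q\sum_{Q\mid j}|\rho(j)|$. Then for every $\theta$,
\begin{equation}\label{e:sigma}
\sum_{a\bmod Q}|\widehat w(\theta+a/Q)|^2\le\sigma(Q).
\end{equation}

\begin{lem}\label{l:bilinear}
Fix $m$ and $\xi\in\bbr$. If $g_1,g_2$ are bounded by $1$ and supported on $O(X)$ integers, then
\[
\sum_{n,h}w(Dh)e(\xi h)g_1(x_1)g_2(x_2)\ll N\sigma(\alpha_1\alpha_2)^{1/2}.
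\]
\end{lem}
\begin{proof}
Translating $g_i$, we may assume that $\beta_i=0$. By \eqref{e:inverse}, the points $(x_1,x_2)$ then run once through a union of residue classes modulo $D$, and $Dh=\alpha_1x_2-\alpha_2x_1$. We treat each class separately and absorb the congruence conditions into $g_1$ and $g_2$. The sum becomes
\[
\int_0^1\widehat w(\theta+\xi/D)\,\widehat g_1(\alpha_2\theta)\,\widehat g_2(-\alpha_1\theta)\,d\theta .
\]
Let $Q=\alpha_1\alpha_2$, and replace $\theta$ by $\theta+a/Q$, where $0\le\theta<1/Q$ and $a$ runs modulo $Q$. Since $\gcd(\alpha_1,\alpha_2)$ divides $D$, the map $a\mapsto(a\bmod\alpha_1,a\bmod\alpha_2)$ is at most $D$ to one. By the Cauchy--Schwarz inequality in $a$ and \eqref{e:sigma}, the integral is
\[
\ll\sigma(Q)^{1/2}\int_0^{1/Q}\big(G_1(\theta)G_2(\theta)\big)^{1/2}d\theta,
\]
where
\[
G_1(\theta)=\sum_{a\bmod\alpha_1}|\widehat g_1(\alpha_2\theta+a/\alpha_1)|^2,\qquad
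G_2(\theta)=\sum_{a\bmod\alpha_2}|\widehat g_2(-\alpha_1\theta-a/\alpha_2)|^2.
\]
By Parseval's identity, $\int_0^{1/Q}G_1=\|g_1\|_2^2/\alpha_2\ll X/M=N$. The same bound holds for $G_2$, and the lemma follows.
\end{proof}

\begin{lem}\label{l:sigma}
We have $\bbe\,\sigma(\alpha_1\alpha_2)^2\ll H^4L^9R^{-1/9}$.
\end{lem}
\begin{proof}
Put
\[
\Psi(\xi)=\sum_j\rho(j)^2e(j\xi)=\int_0^1|\widehat w(\theta)|^2|\widehat w(\theta+\xi)|^2d\theta\ge0 .
\]
Let $Q=\alpha_1\alpha_2$, so that $Q\le C_1M^2\le H$ for a constant $C_1$. The support of $\rho$ contains $O(H/Q)$ multiples of $Q$. Hence
\begin{equation}\label{e:Psi}
\sigma(Q)^2\ll HQ\sum_{Q\mid j}\rho(j)^2=H\sum_{r\mid Q}\ \sideset{}{^*}\sum_{a\bmod r}\Psi(a/r).
\end{equation}
By Lemma~\ref{l:w}, $\Psi(\xi)\le\|\widehat w\|_\infty^2\|w\|_2^2\ll H^3L^9/R$. Applying the large sieve to $\widehat w(\theta+a/r)$ for each $\theta$, we also get
\[
\sum_{r\le C_1M^2}\ \sideset{}{^*}\sum_{a\bmod r}\Psi(a/r)\ll(H+M^4)\|w\|_2^4\ll H^3L^2.
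\]

Let $r\le C_1M^2$. If $r\mid\alpha_1\alpha_2$, then some divisor $r'\ge r^{1/2}$ of $r$ divides $\alpha_1$ or $\alpha_2$. For given $r'$ and $i$, the proportion of $m$ with $r'\mid a_i+\lambda b_im$ is $\ll1/r'+1/M\ll r^{-1/2}$. So the proportion of $m$ with $r\mid\alpha_1\alpha_2$ is $\ll\tau(r)r^{-1/2}\ll r^{-1/3}$. Now average \eqref{e:Psi} over $m$, using the first bound on $\Psi$ for $r\le R^{1/3}$ and the second for $r>R^{1/3}$. This gives
\[
\bbe\,\sigma(\alpha_1\alpha_2)^2\ll H\big(R^{2/3}H^3L^9R^{-1}+R^{-1/9}H^3L^2\big)\ll H^4L^9R^{-1/9}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:minor}]
Fix $m$. By \eqref{e:inverse}, we may regard $W_m$ as a function of $x_1$ and $h$. For fixed $x_1$ it is supported on $O(H)$ values of $h$, and it has total variation $O(1)$. So
\[
W_m=\int_0^1W^*(x_1,\xi)e(\xi h)\,d\xi,\qquad W^*(x_1,\xi)\ll\min(H,\|\xi\|^{-1}),
\]
where $\|\xi\|$ is the distance from $\xi$ to $\bbz$. For each $\xi$, apply Lemma~\ref{l:bilinear} to suitable multiples of $\Lambda(x_1)W^*(x_1,\xi)$ and $\Lambda(x_2)$, restricted to $[X/C,CX]$. By \eqref{e:support}, H\"older's inequality and Lemma~\ref{l:sigma},
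\[
\scal(\Lambda-\Lambda_R)\ll NL^3\,\bbe\,\sigma(\alpha_1\alpha_2)^{1/2}\ll NHL^{3+9/4}R^{-1/36}\ll NH/L.\qedhere
\]
\end{proof}

\section{The dense case II.}
We now evaluate $\scal(\Lambda_R)$ and finish the proof of Theorem~\ref{t:dense}. We need four classical estimates. In them, $B$ is any fixed positive number and $Q$ is a positive integer bounded by a fixed power of $L$. The sequence $u$ is supported in $[X/C,CX]$, and $P(t)=\sum_xu(x)x^{it}$.
\begin{enumerate}
\item[(a)] (Primes in short intervals; contained in \cite{PPS}.) If $X^{2/3}\le y\le X$ and $I\subseteq[X/C,CX]$ is an interval of length at most $y$, then for every $r$,
\[
\sum_{x\in I,\ x\equiv r\bmod Q}(\Lambda(x)-\chi_Q(x))\ll yL^{-B}.
\]
\item[(b)] (The mean value theorem \cite[Theorem 9.1]{IK}.) $\int_{-X}^X|P(t)|^2dt\ll X\|u\|_2^2$.
\item[(c)] (Gallagher's lemma \cite[Theorem 1]{Ga}.) For $T_0\ge1$,
\[
\int_{-T_0}^{T_0}|P(t)|^2dt\ll T_0^2\int_0^\infty\Big|\sum_{y<x\le ye^{1/T_0}}u(x)\Big|^2\frac{dy}y .
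\]
\item[(d)] (Van der Corput's estimate \cite[Theorems 5.11 and 5.13]{Ti}.) Let $l\ge3$ be fixed and $J=2^{l-1}$. If $g$ is real and smooth, and $|g^{(l)}|\asymp\omega$ on an interval of length $M_1\ge1$, then the sum of $e(g(j))$ over the integers of this interval is
\[
\ll M_1\omega^{1/(2J-2)}+M_1^{1-2/J}\omega^{-1/(2J-2)}.
\]
\end{enumerate}

\begin{lem}\label{l:Phi}
There is $c'>0$ such that, for every $m_0$ and $M^3\le|t|\le X$,
\[
\Phi(t):=\bbe\,\one_{m\equiv m_0\bmod Q}\,(\alpha_1/\alpha_2)^{it}\ll M^{-c'}.
\]
\end{lem}
\begin{proof}
We have $\alpha_i=\lambda b_i(m+\rho_i)$, where $\rho_i=a_i/(\lambda b_i)$, and $\rho_1\ne\rho_2$ because $D\ne0$. Write $m=m_0+Qj$, so that $j$ runs over an interval of length $M_1=M/Q$. Up to a constant, the phase is
\[
g(j)=\frac t{2\pi}\big(\log(m+\rho_1)-\log(m+\rho_2)\big).
\]
For fixed $l$ we have $|g^{(l)}(j)|\asymp\omega:=(|t|/M)M_1^{-l}$. Choose $l$ with $M_1^{-3/2}<\omega\le M_1^{-1/2}$. Since $|t|/M\ge M_1^2$, we have $l\ge3$. Since $X$ is at most a fixed power of $M_1$, the integer $l$ is bounded. As $J\ge4$, estimate (d) bounds the sum over $j$ by $O(M_1^{1-1/(4J-4)}+M_1^{1-1/J})$.
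\end{proof}

\begin{lem}\label{l:slopes}
Let $\Theta(m,x_1,x_2)$ be bounded by $1$ and have period $Q$ in each variable. Then
\[
\bbe\sum_{x_1,x_2\in\bbz}W_m(x_1,x_2)\Theta(m,x_1,x_2)\big(\Lambda(x_1)\Lambda(x_2)-\chi_Q(x_1)\chi_Q(x_2)\big)\ll NHL^{-B}.
\]
\end{lem}
\begin{proof}
Since $B$ is arbitrary, we may assume that $\Theta$ is the indicator function of a single class $(m_0,r_1,r_2)$ modulo $Q$. Write the difference as
\[
(\Lambda-\chi_Q)(x_1)\,\Lambda(x_2)+\chi_Q(x_1)\,(\Lambda-\chi_Q)(x_2).
\]
Take either of the two products. Let $u_1$ be its first factor, restricted to $(X,2X]$ and to the class $r_1$. Let $u_2$ be its second factor, restricted to $[X/C,CX]$ and to the class $r_2$. Then $u_i\ll L$. Put $P_i(t)=\sum_xu_i(x)x^{it}$, and write $\psi(s)=\int\widetilde\psi(t)e^{its}dt$, where $\widetilde\psi$ is a Schwartz function. The sum to be estimated equals
\[
\frac1K\int_{\bbr}\widetilde\psi(t/K)\,P_1(-t)P_2(t)\Phi(t)\,dt .
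\]
Recall that $X^2/K\asymp NH$. The range $|t|>X$ contributes $O(1)$, because $X/K\asymp H/M$ exceeds a fixed positive power of $X$ and $\widetilde\psi$ decays rapidly. By (b),
\begin{equation}\label{e:mean}
\int_{-X}^X|P_i(t)|^2dt\ll X^2L^2\qquad(i=1,2).
\end{equation}
So by Lemma~\ref{l:Phi}, the range $M^3\le|t|\le X$ contributes $O(NHL^2M^{-c'})$.

Finally, one of the $u_i$ is a restriction of $\Lambda-\chi_Q$. By (a), its sum over any interval of length $O(X/M^3)$ is $O(XM^{-3}L^{-B-1})$. For this $i$, estimate (c) with $T_0=M^3$ gives $\int_{-T_0}^{T_0}|P_i|^2\ll X^2L^{-2B-2}$. We use \eqref{e:mean} for the other factor, and find that the range $|t|\le M^3$ contributes $O(NHL^{-B})$.
\end{proof}

\begin{prop}\label{p:major}
We have $\scal(\Lambda_R)\gg NH$.
\end{prop}
\begin{proof}
Let $q\le R$ be square-free and put $Q=qD$. By \eqref{e:inverse}, the class of $(m,x_1,x_2)$ modulo $Q$ determines whether $(x_1,x_2)$ comes from a pair of integers $(n,h)$. If it does, the class also determines $h$ modulo $q$. Moreover $|\chi_p-1|\le1$. So in the term of $\scal(\Lambda_R)$ indexed by $q$, Lemma~\ref{l:slopes} allows us to replace $\Lambda(x_1)\Lambda(x_2)$ by $\chi_Q(x_1)\chi_Q(x_2)$. Taking $B=361$, the total error is $O(NH/L)$.

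Let $I_m=\iint W_m\,dx_1dx_2$, so that $I_m\asymp X^2/K\asymp NH$. Summing first over $x_2$ and then over $x_1$, we see that the sum of $W_m$ over a class of $(x_1,x_2)$ modulo $Q$ is $I_m/Q^2+O(X)$. The affine map $(n,h)\mapsto(x_1,x_2)$ of $(\bbz/Q\bbz)^2$ has an image of size $Q^2/D$, and its fibers have equal size. Since $XL^{O(1)}=o(NH)$, we obtain
\[
\scal(\Lambda_R)=\bbe\,\frac{I_m}D\sum_{q\le R}\mu(q)^2\mathfrak a_m(q)+o(NH),
\]
where $\mathfrak a_m(q)$ is the mean over $(n,h)$ modulo $Q$ of
\[
\prod_{p\mid q}(\chi_p(x_0)-1)\prod_{p\mid qD}\chi_p(x_1)\chi_p(x_2).
\]

This mean factors over the primes. By \eqref{e:hyp}, $D$ and $\lambda$ have the same prime factors, and none of these ever divides $x_0x_1x_2$. If $p\nmid\lambda$, then $(x_1,x_2)$ is uniformly distributed modulo $p$, so $\chi_p(x_1)\chi_p(x_2)$ has mean $1$. In this case $x_0=0$ is a line in $\mathbb F_p^2$ with direction $(\alpha_1,\alpha_2)$. Let $k_p$ be the number of its points with $x_1x_2\neq0$. Then
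\[
\mathfrak a_m(q)=\Big(\frac{\lambda}{\varphi(\lambda)}\Big)^2\prod_{p\mid q}\epsilon_p,\qquad
\epsilon_p=\begin{cases}\dfrac1{p-1}&\text{if }p\mid\lambda,\\[3mm] \dfrac1{p-1}-\dfrac{pk_p}{(p-1)^3}&\text{if }p\nmid\lambda.\end{cases}
\]
The possible values of $k_p$ are $p-1$, $p-2$ and $0$. They give $\epsilon_p=-(p-1)^{-2}$, $(p-1)^{-3}$ and $(p-1)^{-1}$, respectively. The last case occurs only if the line is a coordinate axis, and then $p\mid\alpha_1\alpha_2$. As $\lambda$ is even,
\[
\prod_p(1+\epsilon_p)\ge\prod_{p\ge3}\big(1-(p-1)^{-2}\big)>0
\]
for every $m$. For the tail of the series we have
\[
\sum_{q>R}\mu(q)^2\prod_{p\mid q}|\epsilon_p|\le R^{-1/2}\prod_p(1+p^{1/2}|\epsilon_p|)\ll R^{-1/2}\tau(\alpha_1)\tau(\alpha_2).
\]
As $m$ varies, $\alpha_i$ takes distinct values of size $O(M)$, so $\bbe\,\tau(\alpha_i)^2\ll L^3$. Hence the tail is $o(1)$ on average, and the proposition follows.
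\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dense}]
By Propositions~\ref{p:minor} and~\ref{p:major}, $\scal(\Lambda)\gg NH$. So there is $m$ with
\[
\sum_{n,h}W_m(x_1,x_2)\Lambda(x_0)\Lambda(x_1)\Lambda(x_2)\gg NH.
\]
Each term is $O(L^3)$, and the non-zero terms satisfy \eqref{e:support}. There are $O(NH^{1/2})$ terms in which $x_0$ is a proper prime power. Since $h$ and $x_i$ determine $n$, there are $O(HX^{1/2})$ terms in which $x_1$ or $x_2$ is a proper prime power. Both numbers are $o(NH/L^3)$, which proves the theorem.
\end{proof}

\section{The general case.}
We first put the three steps together.

\begin{proof}[Proof of Theorem~\ref{t:model}]
Changing the signs of the $F_i$ and interchanging them if necessary, we may assume that $b_1,b_2,D>0$. Let $\eta$ be given by Theorem~\ref{t:classes}, let $k=\lceil4/\eta\rceil$, and let $H$ be a large integer. Apply Theorem~\ref{t:dense} with $\kappa=\eta/8$ and $A=5k$, and fix the resulting $m$.

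Let $\hcal$ be the set of $h$ for which $q_h$ is a positive prime not exceeding $H$ and $|B_h|\ge H^\eta$. Let $g_i(y)$ be $1$ if $y+\beta_i$ is prime, and $0$ otherwise. By Theorem~\ref{t:classes}, only $O(NH^{1-\eta})$ of the pairs found in Theorem~\ref{t:dense} have $h\notin\hcal$. Therefore
\[
\sum_{|n|\le CN}\sum_{h\in\hcal}g_1(\alpha_1n+b_1h)g_2(\alpha_2n+b_2h)\gg\frac{NH}{(\log H)^3}.
\]
The moduli $q_h$ are distinct primes, and the coefficients $\alpha_i,b_i$ are $O(M)$. By Theorem~\ref{t:transfer}, inserting the factor $\nu_h(n)$ changes this sum by $O(MNH^{1-\eta/4})=O(NH^{1-\eta/8})$. So the same lower bound holds with this factor.

We have $\nu_h\le H^{1-\eta}$, and $\nu_h(n)\ne0$ only if $z+\lambda(n,h)\in\Delta z$. Hence we get $\gg NH^\eta(\log H)^{-3}$ distinct points $V^m(z+\lambda(n,h))$ of $\Delta z$ at which $F_1$ and $F_2$ are prime. Their norms are $O(MN)=O(NH^{\eta/8})$. Given a large $T$, we take $H$ as large as possible subject to this bound being at most $T$. Since $N=H^{5k}$, the theorem follows.
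\end{proof}

We turn to the setting of Theorem~\ref{t:main}. After rescaling the variables of the $f_i$, we may assume that $v$ is a primitive vector, and then so are all the points of $\ocal$. Let $f_i'$ be the linear part of $f_i$, and let $\Gamma(q)$ be the kernel of reduction modulo $q$.

\begin{lem}\label{l:choice}
The group $\Gamma$ contains transvections $t_j(x)=x+\ell_j(x)u_j$, $1\le j\le d$, with $\ell_j$ and $u_j$ integral, such that
\begin{enumerate}
\item $\ell_1,\dots,\ell_d$ are linearly independent,
\item $\ell_i(u_j)\ne0$ for $i\ne j$,
\item $f_1'(u_2)$, $f_2'(u_2)$ and $D_0=f_1'(u_1)f_2'(u_2)-f_2'(u_1)f_1'(u_2)$ are non-zero.
\end{enumerate}
\end{lem}
\begin{proof}
Write a transvection in $\Gamma$ as $x\mapsto x+\ell(x)u$ with $u$ primitive. Then $\ell$ is integral. Its conjugate by $\gamma_j$ has $u_j=\gamma_ju$ and $\ell_j=\ell\circ\gamma_j^{-1}$. The group $\bbg(\bbc)$ is transitive on non-zero vectors, and also on non-zero linear forms. So each requirement defines a non-empty open set of tuples $(\gamma_j)\in\bbg^d$. Since $\bbg^d$ is irreducible and $\Gamma^d$ is dense in it, some tuple in $\Gamma^d$ satisfies all of them.
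\end{proof}

Fix a positive even integer $q_0$ which is divisible by the denominators of the coefficients of $f_1$ and $f_2$, by $\det(\ell_1,\dots,\ell_d)$, by $\ell_i(u_j)$ for all $i\ne j$, and by the numerator of $D_0$. For $3\le j\le d$, let $E_j=\ell_2(u_j)\ell_1-\ell_1(u_j)\ell_2$. This is a non-zero linear form, and $E_j(u_j)=0$. We call $x\in\ocal$ \emph{generic} if $\gcd(f_1(x)f_2(x),q_0)=1$ and none of $\ell_1,\ell_2,E_3,\dots,E_d$ vanishes at $x$.

\begin{lem}\label{l:gcd}
Let $x$ be generic, and let $q$ be a sufficiently large power of $q_0$. Then there is a generic point $y\in\Gamma(q)x$ such that every common prime factor of $\ell_1(y)$ and $\ell_2(y)$ divides $q_0$.
\end{lem}
\begin{proof}
Suppose that $q_0^2\mid q$ and that $q$ exceeds $|\ell_1(x)|$, $|\ell_2(x)|$ and all the $|E_j(x)|$. Then every point of $\Gamma(q)x$ is generic. Call such a point $y$ \emph{$j$-good} if no prime $p\nmid q_0$ divides all of $\ell_1(y),\dots,\ell_j(y)$. Since $x$ is a primitive vector, it is $d$-good. It suffices to pass from a $j$-good point $y$ to a $(j-1)$-good point, for $j\ge3$.

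Let $y'=t_j^{qk}y=y+qk\ell_j(y)u_j$. Then $E_j(y')=E_j(y)\ne0$. By the Chinese remainder theorem, we can choose $k$ so that $p\nmid\ell_1(y')$ for every prime $p$ which divides $E_j(y)$ but not $q_0\ell_j(y)$. Suppose that a prime $p\nmid q_0$ divides $\ell_1(y'),\dots,\ell_{j-1}(y')$. Then $p\mid E_j(y)$, and so $p\mid\ell_j(y)$ by the choice of $k$. Thus $y'\equiv y\bmod p$, and $p$ divides $\ell_1(y),\dots,\ell_j(y)$. This is a contradiction, so $y'$ is $(j-1)$-good.
\end{proof}

\begin{prop}\label{p:congruence}
Let $x$ and $q$ be as in Lemma~\ref{l:gcd}. There is $c>0$ such that, for all large $T$, the orbit $\Gamma(q)x$ has at least $T^{1+c}$ points of norm at most $T$ at which $f_1$ and $f_2$ are prime.
\end{prop}
\begin{proof}
Take $y$ from Lemma~\ref{l:gcd}. Write $\ell_2(y)=e_1z_1$ and $\ell_1(y)=e_2z_2$, where $z_i>0$ is coprime to $q_0$ and all the prime factors of $e_i$ divide $q_0$. Then $z_1$ and $z_2$ are coprime. Put $s_1=\ell_2(u_1)$ and $s_2=\ell_1(u_2)$, and define an affine map $\iota:\bbq^2\to\bbq^d$ by
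\[
\iota(w)=y+(w_1-z_1)\frac{e_1}{s_1}u_1+(w_2-z_2)\frac{e_2}{s_2}u_2 .
\]
We have $\ell_2(\iota(w))=e_1w_1$ and $\ell_1(\iota(w))=e_2w_2$. In particular, $\iota$ is injective. Let $\lambda$ be a power of $q_0$ so large that
\[
k_1=\frac{\lambda e_1}{s_1e_2},\qquad k_2=\frac{\lambda e_2}{s_2e_1},\qquad
a_i=\frac{\lambda e_1}{s_1}f_i'(u_1),\qquad b_i=\frac{\lambda e_2}{s_2}f_i'(u_2)
\]
are integers divisible by $q$. Then $t_1^{k_1}\circ\iota=\iota\circ U$ and $t_2^{k_2}\circ\iota=\iota\circ V$. Hence $\iota(\Delta z)\subseteq\Gamma(q)y=\Gamma(q)x$.

The functions $F_i=f_i\circ\iota$ satisfy $F_i(z+\lambda(n,h))=a_in+b_ih+f_i(y)$. Here $b_1b_2\ne0$, the integer $D=\lambda^2e_1e_2D_0/(s_1s_2)$ is a unit in $\bbz[1/q_0]$, and $f_1(y)f_2(y)$ is coprime to $q_0$. So \eqref{e:hyp} holds, and the proposition follows from Theorem~\ref{t:model}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
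By primitivity, there is $\gamma_0\in\Gamma$ such that $f_1f_2(\gamma_0v)$ is coprime to $q_0$. The same then holds on the coset $\Gamma(q_0^2)\gamma_0$, which is Zariski dense because $\bbg$ is connected. The remaining conditions for $\gamma v$ to be generic define a non-empty open subset of $\bbg$. Hence the set $\Omega$ of $\gamma\in\Gamma$ with $\gamma v$ generic is Zariski dense. In particular it is non-empty, and Proposition~\ref{p:congruence} gives the lower bound $T^{1+c}$.

Let $\Pi$ be the set of $\gamma\in\Gamma$ with $f_1(\gamma v)$ and $f_2(\gamma v)$ prime. If $\gamma\in\Omega$, then by Proposition~\ref{p:congruence} the set $\Pi$ meets $\Gamma(q)\gamma$ for every large power $q$ of $q_0$. Since $q_0$ is even, $\Omega$ lies in the $2$-adic closure of $\Pi$. So a rational polynomial which vanishes on $\Pi$ vanishes on $\Omega$, and hence on $\bbg$. Therefore $\Pi$ is Zariski dense.
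\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:SL2}]
A non-elementary subgroup of $\SL_2(\bbz)$ is Zariski dense in $\SL_2$, and the square of a parabolic element is a transvection. The map $g\mapsto gv$ from $\SL_2$ to $\bba^2$ is dominant. So if $(\ocal,x_1x_2)$ is primitive, Theorem~\ref{t:main} gives the density. If it is not primitive, there is $q$ such that $\gcd(x_1x_2,q)>1$ on all of $\ocal$. Then the points with prime coordinates lie on the finitely many lines $x_i=\pm p$ with $p\mid q$.
\end{proof}

\end{document}
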